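\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\partial}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Combinatorial modulus and random groups]{Combinatorial modulus and the conformal dimension of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the asymptotic value of the conformal dimension of a random group in Gromov's density model, at every density between $0$ and $1/2$. The critical exponent of the first $\ell_p$-cohomology has the same asymptotics. As a consequence, the density of a random group can be read from the group.
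\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A random group of density $d<1/2$ is hyperbolic \cite{G,O1}, and its boundary is a Menger curve \cite{DGP}. The topology of the boundary therefore does not distinguish one random group from another. The next invariants to try are the conformal dimension of the boundary and the critical exponent of $\ell_p$-cohomology. The problem of evaluating such invariants on random groups, and of deciding whether they detect the density, goes back to Gromov \cite[9.B]{G} and Ollivier \cite[IV.b]{O1}.

The conformal dimension is known to grow linearly with the length of the relators, by work of Mackay \cite{M1,M2} and Frost \cite{F}. As far as we know, the rate of growth has not been found, or shown to exist, at any density. In this paper we find it at all densities.

Our approach uses combinatorial modulus and $\ell_p$-cohomology, as studied by Bourdon and Kleiner \cite{BK}. Their scheme, which is easiest to see on the square Sierpinski carpet, has two halves. A submultiplicative inequality spreads an estimate made at one scale to all scales. In the opposite direction, reflections make pieces of curves agree along the sides of tiles, so that they can be assembled into rich families of long curves. A random group has no reflections. We will see that both halves nevertheless have counterparts, and that they lead to the same exponent.

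\subsection{Statement of results}

Fix an integer $m\ge2$ and a density $d\in(0,1/2)$, and put $q=2m-1$. A \emph{random group of density $d$ and length $L$} is presented by $m$ generators and $\lfloor q^{dL}\rfloor$ relators, drawn independently and uniformly from the cyclically reduced words of length $L$. A property holds \emph{a.a.s.} if its probability tends to $1$ as $L\to\infty$.

\subsection*{The conformal dimension}
For a hyperbolic group $\Ga$, let $\Confdim(\D\Ga)$ be the Ahlfors regular conformal dimension of its boundary, and let
$$p_{\ne0}(\Ga)=\inf\{p\ge1~;~\ell_pH^1(\Ga)\ne0\}.$$
Both numbers are quasi-isometry invariants. Define
\begin{equation}\label{cd}
c(d)=\max_{0<\kappa<d}\ \frac{d-\kappa}{\log\big(1+\frac{1-2d}{\kappa}\big)} .
\end{equation}

\begin{theorem}[Theorems \ref{upper} and \ref{lower}]\label{main}
Let $m\ge2$, $0<d<1/2$ and $\eta>0$. A random group $\Ga$ of density $d$ and length $L$ satisfies a.a.s.
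$$c(d)-\eta\ \le\ \frac{p_{\ne0}(\Ga)}{L\log(2m-1)}\ \le\ \frac{\Confdim(\D\Ga)}{L\log(2m-1)}\ \le\ c(d)+\eta .$$
\end{theorem}

The function $c$ is convex and strictly increasing. One has $c(d)\sim d/|\log d|$ as $d\to0$, and $c(d)\sim\frac1{16(1-2d)}$ as $d\to1/2$.

The closest earlier result is due to Mackay \cite{M2}. For $d<1/8$ he showed that $\Confdim(\D\Ga)/(L\log q)$ lies between two constant multiples of $d/|\log d|$. At higher densities, an upper bound of order $1/(1-2d)$ for this ratio appears in \cite{M1}, and Frost \cite{F} proved that it stays bounded away from $0$ for each $d<1/2$. For $d>1/3$, lower bounds also come from fixed point properties on $L_p$-spaces \cite{DM,Op}.

\subsection*{Recovering the density}
Mackay \cite{M2} observed that the conformal dimension and the Euler characteristic $\chi$ together determine a small density roughly. Theorem \ref{main} makes this exact, in the whole hyperbolic range.

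\begin{corollary}\label{density}
For $i=1,2$ let $\Ga_i$ be a random group with $m_i$ generators, density $d_i$ and length $L_i$, where $0<d_1<d_2<1/2$.
\begin{enumerate}
\item If $m_1=m_2$ and $L_1=L_2$, then a.a.s. $\Ga_1$ and $\Ga_2$ are not quasi-isometric.
\item The ratio $\Confdim(\D\Ga_i)/\log\chi(\Ga_i)$ converges in probability to $c(d_i)/d_i$, which is a strictly increasing function of $d_i$. In particular, however $L_1$ and $L_2$ tend to infinity, the probability that $\Ga_1$ and $\Ga_2$ are isomorphic tends to $0$.
\end{enumerate}
\end{corollary}

\subsection{Discussion of the proofs}

Put $\eps=\frac12-d$.

\subsection*{Counting relations}
Both bounds rest on one estimate (Theorem \ref{count}). Up to a small error in the exponent, $\Ga$ has at most $q^{P/2-\eps LF}$ relations of length $P$ and area at least $F$. For $F=0$ this is Ollivier's theorem on the cogrowth of random groups \cite{O2}, and our proof adapts his. A first moment argument handles the lengths $P\le KL$, and a submultiplicative inequality handles the others.

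\subsection*{An admissible function}
For $x\in\Ga$, let $h(x)$ be the least value of $P/2-\eps LF$ on the loops through $1$ and $x$, with $\eps$ slightly decreased. The counting estimate tells us for which $p$ the function $\rho=\exp(-\theta h/L)$ is $p$-summable. It remains to find a large $\theta$ for which $\rho$ is admissible for curves of definite diameter. On a van Kampen diagram, a shortest path problem produces a $1$-cochain $\omega$ with circulation $2\eps L$ around each face, and such that $|\omega|+|dh|\le1$. We apply Stokes' formula to $\rho\,\omega$. Every face contributes a non-negative amount when $\theta=1/c(d)$.

\subsection*{Matching tiles}
The worst face in that argument is a trapezoid. Its bottom has length $\kappa L$, its two vertical sides have length $(d-\kappa)L$, and its top has length $(\kappa+1-2d)L$. For the lower bound we tile random half-planes by relators of nearly this shape. For each bottom word we select a bijection between the possible left and right sides. These bijections are analogous to the reflections in \cite[Section 4]{BK}.

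Taken together, the half-planes form a round tree in the sense of Gromov \cite[7.C]{G}. Round trees are also the source of the lower bounds in \cite{M1,M2,F}, where they are embedded quasi-isometrically. Ours need not be embedded. We only use that two independent half-planes rarely collide, and we prove this by exchanging their sides and applying the counting estimate again.

\subsection{Organization of the paper}
Section \ref{prelim} collects the results that we quote. Relations are counted in Section \ref{counting}. Sections \ref{sec-upper} and \ref{sec-lower} contain the upper and lower bounds, and can be read in either order. Section \ref{end} concludes.

\subsection*{Notation and conventions}
We write $\Ga=\FF/N$, where $\FF$ is the free group on the $m$ generators. Elements of $\FF$ are identified with reduced words. Word length, in $\FF$ or in $\Ga$, is denoted by $|\cdot|$, and $(x|y)$ is the Gromov product in $\Ga$ based at $1$. The \emph{area} $A(w)$ of $w\in N$ is the least number of conjugates of relators and their inverses whose product is $w$.

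A \emph{diagram} is a van Kampen diagram. It is a finite, connected, simply connected planar complex $D$, possibly singular, and its boundary word need not be reduced. It has $|D|$ faces, and its boundary walk has length $|\D D|$. It is \emph{minimal} if $|D|$ is the area of its boundary word. A minimal diagram contains no two faces that are mirror images across a common edge, and all its subdiagrams are minimal.

\section{Critical exponents}\label{prelim}

We first translate the upper bound into a statement about paths in the Cayley graph. Then we list the known properties of random groups that will be needed.

\subsection{Combinatorial modulus and $\ell_p$-cohomology}

Let $\Ga$ be a non-elementary hyperbolic group whose boundary is connected and locally connected. Give $\D\Ga$ a visual metric. Let $G_n$ be the cover by the balls of radius $2^{-n}$ centered on a maximal $2^{-n}$-separated set. Let $\mathcal F_r$ be the family of curves in $\D\Ga$ of diameter at least $r$. A function $\rho:G_n\to[0,\infty)$ is \emph{admissible} if, for each curve of $\mathcal F_r$, its sum over the balls meeting the curve is at least $1$. The infimum of $\sum_B\rho(B)^p$ over admissible functions is $\Mod_p(\mathcal F_r,G_n)$.

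The space $\ell_pH^1(\Ga)$ consists of the functions $f:\Ga\to\mathbb R$ whose differential $df$ is $p$-summable on the edges of the Cayley graph, modulo $\ell_p(\Ga)+\mathbb R$.

\begin{theorem}\label{exponents}
\mbox{}
\begin{enumerate}
\item \emph{(Keith--Kleiner, see \cite[Section 3]{BK}; Carrasco \cite{C}.)} If $p\ge1$ and $\lim_n\Mod_p(\mathcal F_r,G_n)=0$ for every $r>0$, then $\Confdim(\D\Ga)\le p$.
\item \emph{(Bourdon--Pajot \cite{BP}; see also \cite[Section 10]{BK}.)} The space $\ell_pH^1(\Ga)$ injects in $\ell_{p'}H^1(\Ga)$ when $p\le p'$, and $p_{\ne0}(\Ga)\le\Confdim(\D\Ga)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{criterion}
Let $\rho\in\ell_p(\Ga)$ be non-negative. Suppose that for every $C_0$ there are $c_0,T>0$ such that
$$\sum_{i=0}^n\rho(x_i)\ge c_0$$
for every edge path $x_0,\dots,x_n$ with $(x_0|x_n)\le C_0$ and $\min_i|x_i|>T$. Then $\Confdim(\D\Ga)\le p$.
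\end{proposition}

\begin{proof}
For $B\in G_n$, take a geodesic ray from $1$ to the center of $B$. Let $x_B$ be a vertex of this ray at the depth corresponding to the visual scale $2^{-n}$. By the definition of a visual metric, there is a constant $C$, independent of $n$, such that $B\mapsto x_B$ is at most $C$-to-one and $|x_B^{-1}x_{B'}|\le C$ whenever $B\cap B'\ne\emptyset$. Also, given $r$, there is $C_0$ such that $(x_B|x_{B'})\le C_0$ whenever $n$ is large and $B,B'$ contain points at distance at least $r$.

Let $\rho_n(B)$ be the sum of $\rho/c_0$ over the closed $C$-ball about $x_B$. The balls meeting a curve of $\mathcal F_r$ contain a chain that joins two points at distance at least $r$. Join the corresponding vertices $x_B$ by geodesics, and erase loops. For large $n$ this gives a simple path to which the hypothesis applies. Thus $\rho_n$ is admissible. The sum $\sum_B\rho_n(B)^p$ is at most a constant times a tail of the series $\sum\rho^p$, so it tends to $0$. Now apply Theorem \ref{exponents}(1).
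\end{proof}

\subsection{Random groups}

From now on $\Ga$ is a random group of density $d$ and length $L$, and $\eps=\frac12-d$.

\begin{theorem}\label{random}
There is a constant $C_1=C_1(d)$ such that, for each $\eps_1\in(0,\eps)$, the following hold a.a.s.
\begin{enumerate}
\item \emph{(\cite{O3}, \cite[Theorem 13]{O1}.)} Every $w\in N$ satisfies $|w|\ge2\eps_1LA(w)$. Geodesic triangles in the Cayley graph are $C_1L$-thin.
\item \emph{(\cite{G,O1}.)} The presentation complex is aspherical.
\item \emph{(\cite{DGP}.)} The boundary $\D\Ga$ is a Menger curve.
\end{enumerate}
\end{theorem}

By (3), the previous subsection applies to $\Ga$.

\begin{lemma}\label{function}
One has
\begin{equation}\label{cd2}
c(d)=\max_{\lambda>1}\ \frac1{\log\lambda}\Big(d-\frac{1-2d}{\lambda-1}\Big).
\end{equation}
The function $c$ is convex and continuous on $(0,1/2)$, and $c(d)/d$ is strictly increasing. Moreover $c(d)\sim d/|\log d|$ as $d\to0$, and
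$$\frac{d^2}{4(1-2d)}\le c(d)\le\frac{(1-d)^2}{4(1-2d)} .$$
\end{lemma}

\begin{proof}
The quotient in (\ref{cd}) is positive and tends to $0$ at both ends of the interval, so the maximum exists. The substitution $\kappa=(1-2d)/(\lambda-1)$ gives (\ref{cd2}). For fixed $\lambda$, the expression in (\ref{cd2}) is affine in $d$, and its quotient by $d$ is strictly increasing. This gives convexity, continuity and monotonicity.

For the behaviour at $0$, note that $c(d)\le d/\log\frac{1-d}d$, and test (\ref{cd}) with $\kappa=d/|\log d|$. The last two bounds follow from $\frac y{1+y}\le\log(1+y)\le y$.
\end{proof}

\section{Counting relations}\label{counting}

In this section relations are counted with a weight that records their area. For real $P\ge0$ set
$$Z(P)=\max_{0\le n\le P}\ \sum_{w\in N,\ |w|=n}q^{\eps LA(w)-|w|/2}.$$

\begin{theorem}\label{count}
For every $\delta>0$, a.a.s. one has $Z(P)\le q^{\delta(P+L)}$ for all $P\ge0$.
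\end{theorem}

\subsection{Bounded scales}

The device of ordering the relators by multiplicity in the next proof is Ollivier's \cite[Chapter V]{O1}.

\begin{lemma}\label{bounded}
For all $K,\delta>0$, a.a.s. $Z(KL)\le q^{\delta L}$.
\end{lemma}

\begin{proof}
Let $w\in N$ be non-trivial, with $|w|\le KL$. Take a minimal diagram for $w$. By Theorem \ref{random}(1) it has $F\le K'$ faces, where $K'$ does not depend on $L$. Each face carries one of the relators. Number the relators that occur from $1$ to $n$, so that their multiplicities satisfy $m_1\ge\dots\ge m_n$.

The \emph{shape} of the diagram consists of the unlabelled planar complex, its base vertex, and the following data for each face: the number of its relator, the place where the relator starts, and the direction in which it is read. Since $w$ is reduced and the relators are cyclically reduced, only the base vertex can have valence one. The $1$-skeleton is therefore a subdivision of a plane graph with boundedly many edges. It follows that the number of shapes is bounded by a polynomial in $L$.

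Fix a shape that can arise. Let $E_j$ be the number of edges that have exactly $j$ of their two sides on a face. Then $|w|=2E_0+E_1$ and $LF=E_1+2E_2$, so
\begin{equation}\label{euler}
|w|/2-\eps LF=E_0+dLF-E_2 .
\end{equation}
The $E_0$ edges that lie on no face form boundedly many arcs, each labelled by a subword of $w$. They can be labelled in $O(q^{E_0})$ ways.

A side of an edge which lies on a face has a \emph{position} $(i,j)$, meaning that it carries the $j$th letter of the $i$th relator. The two sides of one edge never have the same position. Otherwise the two faces would be mirror images, or a letter would equal its inverse. For each of the $E_2$ inner edges, call the lexicographically larger of its two positions \emph{forced}. Let $\kappa_i$ be the number of forced positions in the $i$th relator. Then $E_2\le\sum_im_i\kappa_i$.

Let $X_i$ be the number of $i$-tuples of distinct members of the random list of relators that satisfy the gluing conditions among the faces numbered $1,\dots,i$. Put $S_i=\sum_{j\le i}(dL-\kappa_j)$. The letter in a forced position is determined by an earlier letter. So, given the first $j-1$ words, at most $2q^{L-\kappa_j}$ reduced words can serve as the $j$th. There are at least $q^L$ cyclically reduced words of length $L$. Hence $\mathbb EX_i\le2^iq^{S_i}$. Fix $\delta'>0$. By Markov's inequality and a union bound, a.a.s.
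$$X_i\le q^{S_i+\delta'L}\quad\text{for all shapes and all }i.$$

Assume this. If the shape is realized, then every $X_i$ is at least $1$, and so every $S_i$ is at least $-\delta'L$. Setting $m_{n+1}=0$ and summing by parts, we get
$$dLF-E_2\ \ge\ \sum_im_i(dL-\kappa_i)\ =\ \sum_i(m_i-m_{i+1})S_i\ \ge\ S_n-(m_1-1)\delta'L .$$
Thus $X_n\le q^{dLF-E_2+K'\delta'L}$. By (\ref{euler}), the words with a minimal diagram of this shape have total weight $O(q^{K'\delta'L})$. Take $\delta'<\delta/K'$ and sum over the shapes.
\end{proof}

\subsection{Submultiplicativity}

For $w_1,w_2\in\FF$ with $w_1w_2\in N$, define
$$\langle w_1,w_2\rangle=q^{\eps LA(w_1w_2)-(|w_1|+|w_2|)/2}.$$

\begin{lemma}\label{pairs}
The sum of $\langle w_1,w_2\rangle$ over all such pairs with $|w_1|+|w_2|\le P$ is at most $2(P+1)^3Z(P)$.
\end{lemma}

\begin{proof}
Write $w_1=y_1z$ and $w_2=z^{-1}y_2$, where these words and $w=y_1y_2$ are reduced as written. The pair is determined by $w$, $|y_1|$ and $z$. Its weight is $q^{\eps LA(w)-|w|/2}q^{-|z|}$. Finally $\sum_{|z|\le P}q^{-|z|}\le2(P+1)$.
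\end{proof}

\begin{lemma}\label{submult}
Assume that geodesic triangles are $C_1L$-thin. There is a constant $C$, independent of $L$, with the following property. If $P=xL$ is an integer with $x\ge20$, and $R=CL\log x$, then
$$\sum_{w\in N,\ |w|=P}q^{\eps LA(w)-P/2}\ \le\ q^R\max_{\substack{P_1+P_2=P\\P_1,P_2\ge P/5}}Z(P_1+R)\,Z(P_2+R).$$
\end{lemma}

\begin{proof}
Cut the loop of $w$ into four arcs of length at least $P/5$. Join the endpoints of each arc by a geodesic. In a geodesic quadrilateral, one of the two pairs of opposite sides comes within distance $4C_1L$. Each geodesic lies within distance $O(L\log x)$ of its arc, by \cite[III.H.1.6]{BH} applied to the metric divided by $L$. So there are vertices on two opposite arcs at distance at most $R_0=C_2L\log x$, where $C_2$ depends only on $C_1$.

In other words $w=w'w_1w''$, where $P_1=|w_1|$ and $P_2=|w'|+|w''|$ are at least $P/5$, and $w_1$ is equal in $\Ga$ to a word $y$ with $|y|\le R_0$. We have $A(w)\le A(w_1y^{-1})+A(w'yw'')$, and therefore
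$$q^{\eps LA(w)-P/2}\le q^{R_0}\,\langle w_1,y^{-1}\rangle\,\langle w'y,w''\rangle .$$
There are at most $P+1$ values of $P_1$, and at most $2q^{R_0}$ words $y$. Once these are fixed, the two pairs determine $w$. By Lemma \ref{pairs}, the sum in the statement is at most
$$8(P+R_0+1)^7q^{2R_0}\max Z(P_1+R_0)Z(P_2+R_0).$$
The factor in front of the maximum is at most $q^R$ if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
We may take $\delta\le1$. Put $z(x)=L^{-1}\log_qZ(xL)$ and $\phi(x)=\delta(x-\sqrt x)$. On $[4,\infty)$ the function $\phi$ is increasing and $1$-Lipschitz, and it is at least $\delta$. Choose $K\ge20$ so large that $C\log x\le\delta\sqrt x/10$ for all $x\ge K$. By Lemma \ref{bounded}, a.a.s. $z\le\phi$ on $[4,K]$.

We extend this inequality to $[4,\infty)$ by induction on the integer $P=xL>KL$. Suppose that $x_1+x_2=x$ and $x_1,x_2\ge x/5$. Then $4\le x_i\le x_i+C\log x<x$ and $\sqrt{x_1}+\sqrt{x_2}\ge1.3\sqrt x$. By Lemma \ref{submult} and the induction hypothesis, the sum over the words of length $P$ is at most $q^{Ly}$, where
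$$y=\max\big(\phi(x_1)+\phi(x_2)\big)+3C\log x\le\delta(x-1.3\sqrt x)+3C\log x\le\phi(x).$$
This completes the induction. Hence $Z(P)\le q^{\delta(P+4L)}$ for all $P$. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{An admissible function}\label{sec-upper}

Here we construct a function to which Proposition \ref{criterion} applies.

\begin{theorem}\label{upper}
For every $\eta>0$, a.a.s. $\Confdim(\D\Ga)\le(c(d)+\eta)L\log q$.
\end{theorem}

For $\delta>0$ set
$$\eps'=\frac\eps{1+\delta},\qquad d'=\frac12-\eps',\qquad\theta=\frac1{c(d')},\qquad p=(1+\delta)\,c(d')\,L\log q .$$
Since $c$ is continuous, we can fix $\delta$ so that $(1+\delta)c(d')\le c(d)+\eta$. Fix $\eps_1\in(\eps',\eps)$. For the rest of this section, $L$ is large and $\Ga$ is one group that satisfies the conclusions of Theorem \ref{random}, and that of Theorem \ref{count} with $\delta/4$ in place of $\delta$. Constants may now depend on $\Ga$.

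For $x\in\Ga$ define
$$h(x)=\min\Big\{\frac{|w_1|+|w_2|}2-\eps'LA(w_1w_2)\Big\},\qquad\rho(x)=\exp\Big(-\frac{\theta h(x)}L\Big),$$
where $w_1,w_2\in\FF$ represent $x$ and $x^{-1}$ respectively. By Theorem \ref{random}(1) the minimum exists, and
\begin{equation}\label{linear}
h(x)\ge(1-\eps'/\eps_1)\,|x| .
\end{equation}

\begin{lemma}\label{mass}
The function $\rho$ belongs to $\ell_p(\Ga)$.
\end{lemma}

\begin{proof}
If $(w_1,w_2)$ realizes $h(x)$, then
$$\rho(x)^p=q^{-(1+\delta)h(x)}=q^{-\delta(|w_1|+|w_2|)/2}\langle w_1,w_2\rangle .$$
The pair determines $x$. By Lemma \ref{pairs},
$$\sum_x\rho(x)^p\le\sum_{P\ge0}2(P+1)^3q^{-\delta P/2}Z(P)<\infty.\qedhere$$
\end{proof}

\subsection{A calibration}

A $1$-cochain is an antisymmetric function on oriented edges. Faces are oriented counterclockwise.

\begin{lemma}\label{calibration}
Let $\Omega$ be a minimal diagram with base vertex $o$ on its boundary. Let $z\mapsto\bar z$ be its map to the Cayley graph, with $\bar o=1$. There are a function $H$ on the vertices of $\Omega$ and a $1$-cochain $\omega$ such that:
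\begin{enumerate}
\item $H(o)=0$, and $|\omega|+|dH|\le1$ on every edge;
\item $\omega(\D f)=2\eps'L$ for every face $f$;
\item $H(z)\ge h(\bar z)$ for every boundary vertex $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega$ is contractible, there is a $1$-cochain $\varphi$ with $\varphi(\D f)=2\eps'L$ for all faces $f$. Give an oriented edge $e$ the \emph{cost} $1-\varphi(e)$. A simple cycle bounds a minimal diagram $D$, so its cost $|\D D|\pm2\eps'L|D|$ is non-negative. Going back and forth along an edge costs $2$. Hence no closed walk has negative cost.

Let $u(z)$ be the least cost of a walk from $o$ to $z$, and $v(z)$ the least cost of a walk from $z$ to $o$. By the triangle inequality, the cochains $\alpha=\varphi+du$ and $\beta=\varphi-dv$ are at most $1$ on every oriented edge. So $|\alpha|\le1$ and $|\beta|\le1$. Set
$$H=\frac{u+v}2,\qquad\omega=\frac{\alpha+\beta}2 .$$
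Then $dH=(\alpha-\beta)/2$, so $|\omega|+|dH|=\max(|\alpha|,|\beta|)$. This gives (1), and (2) is clear.

To prove (3), take a closed walk $\gamma$ through $o$ and $z$ of cost $2H(z)$. Let $D$ be the union of its image and of the bounded complementary components of this image. Then $D$ is a subdiagram. The vertices $o$ and $z$ lie on its boundary, because they lie on the boundary of $\Omega$. Since $D$ is minimal,
\begin{equation}\label{hD}
2h(\bar z)\le|\D D|-2\eps'L|D| .
\end{equation}
Let $W$ be the winding number of $\gamma$, regarded as a $2$-chain supported in $D$. Put $W'=\max(W-1,0)$. We claim that
\begin{equation}\label{winding}
\mathrm{length}(\gamma)\ge|\D D|+\|\D W'\|_1 .
\end{equation}
Indeed, suppose that $\gamma$ traverses an edge $e$ of $D$ exactly $n$ times, and that $j$ sides of $e$ lie outside $D$. Then $n\ge|\D W(e)|$, and these two numbers have the same parity. Also $n\ge1$ if $j\ge1$.
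\begin{itemize}
\item If $j=0$, then $n\ge|\D W(e)|\ge|\D W'(e)|$.
\item If $j=1$, then $n\ge\max(1,|\D W(e)|)\ge1+|\D W'(e)|$.
\item If $j=2$, then $\D W(e)=\D W'(e)=0$ and $n\ge2$.
\end{itemize}
Summing over the edges gives (\ref{winding}). On the other hand
$$\varphi(\gamma)=2\eps'L\sum_fW(f)\le2\eps'L|D|+\alpha(\D W')\le2\eps'L|D|+\|\D W'\|_1 .$$
So the cost of $\gamma$ is at least $|\D D|-2\eps'L|D|$, and (3) follows from (\ref{hD}).
\end{proof}

The next lemma is the place where the value of $\theta$ is used.

\begin{lemma}\label{face}
Let $g:\mathbb R\to(0,\infty)$ be such that $\log g$ is $(\theta/L)$-Lipschitz. For an edge $e$ of $\Omega$, let $g_e$ be the value of $g$ at the mean of $H$ over the endpoints of $e$. Then every face $f$ satisfies $\sum_{e\in\D f}g_e\,\omega(e)\ge0$.
\end{lemma}

\begin{proof}
Let $-\kappa L$ be the sum of the negative values of $\omega$ along $\D f$. We may assume that $\kappa>0$. By (2), the positive values add up to $(\kappa+1-2d')L$. By (1), the total variation of $H$ along $\D f$ is at most
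$$L-(2\kappa+1-2d')L=2(d'-\kappa)L .$$
Thus $\kappa\le d'$, and the oscillation of $H$ on $\D f$ is at most $(d'-\kappa)L$. If $g_*$ is the largest $g_e$ on $\D f$, then the sum in the statement is at least
$$g_*L\Big(\exp\big(-\theta(d'-\kappa)\big)\,(\kappa+1-2d')-\kappa\Big).$$
This is non-negative by the definition (\ref{cd}) of $c(d')=1/\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

By Lemma \ref{mass}, it is enough to check the hypothesis on paths in Proposition \ref{criterion}. Fix $C_0$, and let $T$ be a large integer. Consider a path $x_0,\dots,x_n$ with $(x_0|x_n)\le C_0$ and all $|x_i|>T$. Close it up with geodesics $\gamma_0$ and $\gamma_1$ from $1$ to its endpoints, and fill the resulting loop with a minimal diagram $\Omega$. Take $H$ and $\omega$ from Lemma \ref{calibration}, and let
$$g(y)=\exp\big(-\theta\max(y-T,0)/L\big).$$
Since $|\omega|\le1$, Stokes' formula gives
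\begin{equation}\label{stokes}
\sum_f\sum_{e\in\D f}g_e\,\omega(e)\ \le\ \sum_{e\in\D\Omega}g_e .
\end{equation}
We estimate the two sides, with constants that depend neither on $T$ nor on the path.

\smallskip
\emph{The right side.} By Lemma \ref{calibration}(3) and (\ref{linear}), $H$ grows at least linearly along $\gamma_0$ and $\gamma_1$. These geodesics therefore contribute at most $C_3T$. By Lemma \ref{calibration}(3) again, the path contributes at most $\exp(\theta(T+1)/L)\sum_i\rho(x_i)$.

\smallskip
\emph{The left side.} Let $r$ be the distance to $o$ in the $1$-skeleton of $\Omega$. Then $H(z)\le r(z)$ and $|\bar z|\le r(z)$. Fix an integer $t$ with $C_0<t\le T-L$, and consider the edges that join $\{r=t\}$ to $\{r=t+1\}$. The boundary of each face traverses such edges an even number of times. The boundary of $\Omega$ does so exactly twice, once on each $\gamma_i$. These two boundary edges are therefore linked by a chain of distinct faces, each of which meets $\{r=t\}$.

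In $\Ga$, the distance from $\gamma_0(t)$ to $\gamma_1(t)$ is at least $2t-2C_0$. So the chain has at least $(2t-2C_0)/L$ faces. A face occurs for at most $L$ values of $t$. Letting $t$ vary, we find at least $c_3T^2$ faces on which $H\le T$, provided $T$ is large. Each of them contributes $2\eps'L$ to (\ref{stokes}). By Lemma \ref{face}, the other faces contribute non-negative amounts.

\smallskip
Choose $T$ so that $2\eps'Lc_3T^2\ge C_3T+1$. Then (\ref{stokes}) gives
$$\sum_i\rho(x_i)\ge\exp(-\theta(T+1)/L),$$
as required. \qed

\section{Matching tiles}\label{sec-lower}

We turn to the lower bound, which takes the form of a vanishing theorem.

\begin{theorem}\label{lower}
Let $0<\eta<c(d)$ and $p=(c(d)-\eta)L\log q$. Then a.a.s. $\ell_pH^1(\Ga)=0$.
\end{theorem}

\subsection{Tiles}

By (\ref{cd2}) there are integers $t>k\ge2$, with $k+t$ odd, such that $\lambda=t/k$ satisfies
$$d-\frac{1-2d}{\lambda-1}>(c(d)-\eta)\log\lambda .$$
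Put $M=2\lambda/(\lambda-1)$. For $\kappa>\frac{1-2d}{\lambda-1}$, let
$$\sigma=\frac{1-(1+\lambda)\kappa}2,\qquad\tau=d-\kappa-\sigma>0 .$$
When $\kappa$ decreases to $\frac{1-2d}{\lambda-1}$, the number $\tau$ tends to $0$ and $\sigma$ tends to $d-\frac{1-2d}{\lambda-1}$. So we can fix $\kappa$ and $\delta>0$ such that
\begin{equation}\label{parameters}
\sigma-M\tau-M\delta>(c(d)-\eta)\log\lambda .
\end{equation}

For each large $L$, choose an integer $e\equiv L\pmod2$ with $ke=\kappa L+O(1)$. Since $k+t$ is odd, we can write
$$L=(k+t)e+2s,$$
where $s=\sigma L+O(1)$ is an integer.

Let $a,b$ be two of the generators. A \emph{block} is a reduced word of length $e$ that begins and ends with $a$. A \emph{side} is a reduced word of length $s$ that begins and ends with $b$. Denote by $\cB$ and $\cS$ the sets of blocks and of sides. Their cardinalities are comparable to $q^e$ and $q^s$. A \emph{tile} is a relator of the form
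$$u\,v'\,w^{-1}v^{-1},\qquad u\in\cB^k,\quad w\in\cB^t,\quad v,v'\in\cS .$$
We call $u$ its bottom, $w$ its top, and $v,v'$ its left and right sides. Note that every word of this form is cyclically reduced and has length $L$.

\begin{lemma}\label{matching}
The following hold a.a.s.
\begin{enumerate}
\item For each $u\in\cB^k$ there is a permutation $\pi_u$ of $\cS$ such that, for every $v\in\cS$, some tile has bottom $u$, left side $v$ and right side $\pi_u(v)$.
\item Every word of even length is equal in $\Ga$ to a product of blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A random relator is a tile with prescribed $u,v,v'$ with probability at least $c_4q^{-ke-2s}$, where $c_4>0$ does not depend on $L$. Put
$$\Lambda=c_4q^{-ke-2s}\lfloor q^{dL}\rfloor\,|\cS| .$$
This is comparable to $q^{\tau L}$.

Suppose that $\pi_u$ does not exist. By Hall's theorem there are $I,J\subset\cS$, with $|I|+|J|=|\cS|+1$, such that no tile with bottom $u$ has its left side in $I$ and its right side in $J$. There are at most $2|\cS|^{2i}$ pairs $(I,J)$ of this size with $\min(|I|,|J|)=i$. For each of them, the probability that no such tile exists is at most $\exp(-i\Lambda/2)$. Hence (1) fails with probability at most
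$$2|\cB|^k\sum_{i\ge1}\big(|\cS|^2\exp(-\Lambda/2)\big)^i,$$
which tends to $0$.

(2) Let $\Sigma\subset\Ga$ be the monoid generated by the blocks. Choose $e_0\in[e,2e)$ with $e_0\equiv L\pmod e$. Let $y$ be a reduced word of length $e_0$ whose first and last letters differ from $a$. A random relator has the form $uy^{-1}$, with $u$ a product of blocks, with probability at least a constant times $q^{-e_0}$. We have $e_0\le\kappa L+O(1)$ and $\kappa<d$. A union bound therefore shows that a.a.s. every such $y$ lies in $\Sigma$.

Let $x_1,x_2$ be letters different from $a$. Choose a reduced word $z$ of length $e_0-1$, ending with $b$, such that $x_1z$ and $z^{-1}x_2$ are reduced. Both lie in $\Sigma$, and so does $x_1x_2$. In particular $a^{-2}\in\Sigma$. Since $a^{2e}\in\Sigma$, we get $a^2\in\Sigma$. Finally $ax_2=a^2\cdot a^{-1}x_2$ and $x_1a=x_1a^{-1}\cdot a^2$ lie in $\Sigma$. So $\Sigma$ contains all words of length two.
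\end{proof}

From now on, $L$ is large and $\Ga$ is a group that satisfies the conclusions of Theorem \ref{random}, Theorem \ref{count} and Lemma \ref{matching}. For each pair $(u,v)$ we select one tile as in Lemma \ref{matching}(1).

\subsection{Random half-planes}

A \emph{row} is a bi-infinite sequence of blocks, read along a path in the Cayley graph. Its vertices $x(i)$, $i\in\ZZ$, are the points of the path where one block ends and the next begins.

Start from any row $x_0$. Given the row $x_n$ and a side $v_n$, we build a row $x_{n+1}$ as follows. Let $u_j\in\cB^k$ be the word read from $x_n(kj)$ to $x_n(k(j+1))$. Define sides $v_n(j)$, for all $j\in\ZZ$, by
$$v_n(0)=v_n,\qquad v_n(j+1)=\pi_{u_j}(v_n(j)).$$
Above $u_j$, place the selected tile with left side $v_n(j)$. Consecutive tiles match along their sides, and their tops form the row $x_{n+1}$. We index it so that
$$x_{n+1}(tj)=x_n(kj)\,v_n(j).$$
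Let $v_0,v_1,\dots$ be independent and uniform in $\cS$. Denote by $\mu_{n,i}$ the law of $x_n(i)$ on $\Ga$.

\begin{proposition}\label{collision}
There are constants $C$ and $\gamma$, depending on $L$ but not on the initial row, such that $\|\mu_{n,i}\|_2^2\le C\gamma^n$ for all $n,i$, and
$$\log_q\gamma=-(\sigma-M\tau-M\delta)L+O(1).$$
\end{proposition}

\begin{proof}
We may assume that $n\ge1$. The first $n$ layers of tiles are determined by $\mathbf v=(v_0,\dots,v_{n-1})\in\cS^n$.

\smallskip
\emph{First step: the tiles below $x_n(i)$.} Put $\alpha_n=\beta_n=i$. For $r=n-1,\dots,0$, let $j_r^-$ be the largest integer with $tj_r^-<\alpha_{r+1}$, and let $j_r^+$ be the smallest integer with $tj_r^+>\beta_{r+1}$. Then put $\alpha_r=kj_r^-$ and $\beta_r=kj_r^+$.

On the row $x_r$ keep the $n_r=j_r^+-j_r^-$ tiles that stand between $\alpha_r$ and $\beta_r$. With $n_n=0$, we have $n_r\le n_{r+1}/\lambda+2$, and so $n_r\le M$. The tiles that we keep form a disc diagram whose underlying complex does not depend on $\mathbf v$. It has $F=\sum_rn_r\le Mn$ faces. Its perimeter is
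$$P=2ns+ken_0+\sum_{r=0}^{n-1}(tn_r-kn_{r+1})e=2ns+2ken_0+(t-k)eF .$$
Clearly $P\le LF$. Using $L=(k+t)e+2s$, we obtain
\begin{equation}\label{saturated}
P/2-\eps LF=ns+ken_0+(dL-ke-s)F .
\end{equation}

The boundary of the disc consists of two paths from $x_0(\alpha_0)$ to $x_n(i)$. Let $W^-(\mathbf v)$ be the label of the left one. Let $W^+(\mathbf v)$ be the label of the other, which runs along the bottom and then up the right. Each of these two words determines $\mathbf v$. Indeed $W^\pm(\mathbf v)$ displays the sides $v_r(j_r^\pm)$ at fixed places, and once $v_0,\dots,v_{r-1}$ are known, the map $v_r\mapsto v_r(j_r^\pm)$ is a permutation.

For any $\mathbf v,\mathbf v'\in\cS^n$, form the word
$$w(\mathbf v,\mathbf v')=W^+(\mathbf v)\,W^-(\mathbf v')^{-1}.$$
In this word, sides or their inverses alternate with non-empty products of blocks or the inverses of such products. So it is reduced and has length $P$. It follows that it determines the pair $(\mathbf v,\mathbf v')$.

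\smallskip
\emph{Second step: exchanging sides.} By asphericity, the loop of any $w\in N$ bounds a unique $2$-chain in the Cayley complex. Let $A_0(w)$ be the sum of its coefficients, each cell being oriented by its relator. Then $A_0:N\to\ZZ$ is a homomorphism, and $A_0\le A$. All our tiles are read counterclockwise, so $A_0(w(\mathbf v,\mathbf v))=F$.

Say that $\mathbf v$ and $\mathbf v'$ \emph{collide} if they give the same element $x_n(i)$ of $\Ga$. In that case $y=W^-(\mathbf v)W^-(\mathbf v')^{-1}$ lies in $N$, and
$$w(\mathbf v,\mathbf v')=w(\mathbf v,\mathbf v)\,y,\qquad w(\mathbf v',\mathbf v)=w(\mathbf v',\mathbf v')\,y^{-1}.$$
The values of $A_0$ on these two relations add up to $2F$. So one of the two has area at least $F$. By Theorem \ref{count}, the number of ordered colliding pairs is therefore at most
$$2\,\#\{w\in N~;~|w|=P,\ A(w)\ge F\}\le2q^{P/2-\eps LF+\delta(P+L)}.$$

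Now $\|\mu_{n,i}\|_2^2$ is the number of ordered colliding pairs divided by $|\cS|^{2n}$. We have (\ref{saturated}), $P\le LF$ and $F\le Mn$, while $dL-ke-s=\tau L+O(1)$ is positive. So the proposition holds with $C=2q^{keM+\delta L}$ and
$$\gamma=|\cS|^{-2}q^{s+M(dL-ke-s)+M\delta L}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

Since $L$ is large, we have $p\ge2$, and (\ref{parameters}) gives
\begin{equation}\label{contraction}
\lambda\gamma^{1/p}<1 .
\end{equation}
Let $f:\Ga\to\mathbb R$ have $p$-summable differential. Let $\nabla f(x)$ be the sum of $|df|$ over the edges within distance $L$ of $x$. Then $\nabla f\in\ell_p(\Ga)$.

A probability measure $\mu$ on $\Ga$ satisfies $\|\mu\|_{p/(p-1)}\le\|\mu\|_2^{2/p}$, by interpolation between $\ell_1$ and $\ell_2$. H\"older's inequality and Proposition \ref{collision} then give
\begin{equation}\label{holder}
\mathbb E\,\nabla f(x_n(i))\le(C\gamma^n)^{1/p}\,\|\nabla f\|_{\ell_p(\operatorname{supp}\mu_{n,i})}.
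\end{equation}
Denoting closed balls of $\Ga$ by $B(x,r)$, define
$$\psi(x)=\sum_{n\ge0}(C\gamma^n)^{1/p}\,\|\nabla f\|_{\ell_p(B(x,nL))}.$$
By dominated convergence, $\psi(x)\to0$ as $|x|\to\infty$. We claim that for every $x\in\Ga$ and every product of blocks $u$,
\begin{equation}\label{cauchy}
|f(x)-f(xu)|\le\psi(x)+\psi(xu).
\end{equation}

Extend $u$ to a row with $x_0(0)=x$ and $x_0(i_0)=xu$, and build a random half-plane above it. Put $i_{n+1}=t\lfloor i_n/k\rfloor$, so that $0\le i_n\le\lambda^ni_0$. Each of the sequences $x_n(0)$ and $x_n(i_n)$ moves by at most $L$ at every step. Travel from $x$ up the first sequence, along the $n$th row, and down the second sequence. This yields
$$|f(x)-f(xu)|\le\sum_{r<n}\nabla f(x_r(0))+\sum_{r<n}\nabla f(x_r(i_r))+\sum_{0\le i<i_n}\nabla f(x_n(i)).$$
Take expectations and use (\ref{holder}). The first two sums give at most $\psi(x)$ and $\psi(xu)$. The third gives at most $i_0\lambda^n(C\gamma^n)^{1/p}\|\nabla f\|_p$, which tends to $0$ by (\ref{contraction}). This proves (\ref{cauchy}).

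For any $x,y\in\Ga$, one of $x^{-1}y$ and $x^{-1}ya$ is a product of blocks, by Lemma \ref{matching}(2). Also $f(ya)-f(y)\to0$ as $|y|\to\infty$. Hence (\ref{cauchy}) shows that $f$ has a finite limit at infinity. We may assume that this limit is $0$.

The group $\Ga$ is non-amenable, so there is a constant $C'$ with $\|f_1\|_p\le C'\|df_1\|_p$ for all finitely supported $f_1$. Apply this to $f_1=\max(|f|-y,0)$, and let $y>0$ tend to $0$. We find that $f\in\ell_p(\Ga)$. Therefore $\ell_pH^1(\Ga)=0$. \qed

\section{Recovering the density}\label{end}

It remains to combine the two bounds.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta<c(d)$. The first inequality follows from Theorem \ref{lower} and the injectivity in Theorem \ref{exponents}(2). The second is also part of Theorem \ref{exponents}(2). The third is Theorem \ref{upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
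By Lemma \ref{function} we have $c(d_1)<c(d_2)$. Conformal dimension is a quasi-isometry invariant, so (1) follows from Theorem \ref{main}.

By asphericity, a.a.s. $\chi(\Ga)=1-m+\lfloor q^{dL}\rfloor$, and so $\log\chi(\Ga)\sim dL\log q$. Theorem \ref{main} now gives the limit in (2), and Lemma \ref{function} gives its monotonicity.
\end{proof}

\subsection*{Remarks and questions}

1) If $\D\Ga$ has the Combinatorial Loewner Property, then its $\ell_p$-equivalence relation has a single class for every $p\le\Confdim(\D\Ga)$; see \cite[Section 10]{BK}. For a random group, Theorem \ref{main} gives this conclusion for $p\le(1-o(1))\Confdim(\D\Ga)$. We do not know whether the boundary of a random group has the Combinatorial Loewner Property.

\medskip

2) Theorem \ref{main} does not separate two independent random groups with the same parameters. Are their conformal dimensions a.a.s. different?

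\end{document}
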